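# Special Lagrangian fibrations of compact Calabi–Yau threefolds for metrics exponentially close to Ricci-flat

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goldstein constructed a special Lagrangian torus fibration on one Borcea–Voisin threefold, for a specially glued Kähler metric. We construct such fibrations, including all singular fibres, on a class of simply connected Calabi–Yau threefolds that contains his example and realises 31 non-zero Euler characteristics. The metric can be taken exponentially close to the Ricci-flat metric, in every $C^k$ norm on the whole manifold. We also construct special Lagrangian fibrations on strict Calabi–Yau manifolds of every dimension $n\ge3$.

## 1. Introduction

Let $M$ be a complex $n$-fold with a Kähler form $\omega$ and a nowhere vanishing holomorphic $n$-form $\Omega$. As in [Go1], a real $n$-dimensional submanifold is *special Lagrangian* (SL) if $\omega$ and $\operatorname{Im}\Omega$ vanish on it. An *SL fibration* is a continuous surjection $M\to B$ with compact connected fibres such that:

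- over a dense open set it is a smooth bundle of SL tori;
- every other fibre is SL away from a set of dimension at most $n-2$.

The Strominger–Yau–Zaslow conjecture predicts such fibrations.

### 1.1 Previous results

Tori and hyperkähler rotation give examples with reduced holonomy. For compact manifolds whose Ricci-flat metrics have holonomy $SU(n)$, $n\ge3$, the results known to me are as follows.

- **Smooth metric, whole manifold.** Goldstein [Go1] treats one Borcea–Voisin threefold, of Euler characteristic $0$, and sketches a fourfold. His metric is glued from flat and Eguchi–Hanson pieces.
- **Degenerate metrics.** Gross and Wilson [GW1] treat Borcea–Voisin threefolds. Elmi [El] fibres an open subset of a fibre product of elliptic surfaces.
- **Ricci-flat metric, part of the manifold.** Lu [Lu] found SL tori in Goldstein's threefold. Near maximal degenerations, work of Li [Li] and recent work of Blum–Liu and Li (see [El, §1]) gives SL fibrations on open sets of nearly full volume. Singular fibres are not included.
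- **Lagrangian fibrations without the special condition.** See Castaño-Bernard and Matessi [CM], and Kovalev's fibration of Schoen's threefold (see [AP]).

Non-compact examples are constructed in [Go2, Gr, CJL].

### 1.2 The threefolds

Let $S_1,S_2\to\mathbb P^1$ be relatively minimal rational elliptic surfaces with zero sections. Write $E_i$ for a smooth fibre of $S_i$. Cut the sphere along two disjoint smooth circles, so that $\mathbb P^1=D_1\cup A\cup D_2$ with $D_i$ closed discs and $A$ a closed annulus. Fix $o\in\operatorname{int}A$ and assume:

**(H1)** The fibre of $S_i$ over $o$ has type $I_{m_i}$, $m_i\ge0$. All other singular fibres of $S_i$ lie over $\operatorname{int}D_i$.

The fibre product $S_1\times_{\mathbb P^1}S_2$ is smooth apart from $m_1m_2$ nodes. Let $X$ be the fibre product itself if $m_1m_2=0$, and otherwise a projective small resolution of it. Such a resolution exists if $m_1,m_2\ge2$. Then $K_X$ is trivial and $\chi(X)=2m_1m_2$ [Sc].

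Write $\pi:X\to\mathbb P^1$ for the projection and $X_U=\pi^{-1}(U)$. Since $\pi$ has a section, $\pi_1(X)$ is generated by loops in $E_1$ and $E_2$. These contract in the copies of $S_1$ and $S_2$ cut out by the zero sections. So $X$ is simply connected, and its Ricci-flat metrics have holonomy $SU(3)$.

Fibrewise translations give three holomorphic actions of real 2-tori. Throughout, $\{i,j\}=\{1,2\}$.

- Over a neighbourhood of $D_i$ the family $S_j$ is smooth. So $G_i=H_1(E_j;\mathbb R)/H_1(E_j;\mathbb Z)$ acts on $X$ there.
- Choose a primitive class $a_j\in H_1(E_j;\mathbb Z)$ that is monodromy invariant over $D_i\cup A$. It is the vanishing cycle if $m_j>0$. Translation by $ta_j$, $t\in\mathbb R/\mathbb Z$, is a circle action over a neighbourhood of $D_i\cup A$. Call its generator $V_j$. Over a neighbourhood of $A$, the fields $V_1,V_2$ generate a torus $G_0$.

These actions preserve $\Omega$, and they commute where their domains overlap.

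To see that the circle actions extend over $o$, recall that near an $I_m$ fibre, $m>0$, the surface is a Tate family. It has charts $xy=z$ in which the circle acts with weights $(1,-1)$, where $z$ is a coordinate centred at $o$. The small resolutions of $xy=x'y'$ are toric. So along a singular fibre $X_o$ the local model is
$$z=x_1x_2x_3\ \text{ on }\mathbb C^3,\qquad G_0=\text{the diagonal torus of }SU(3).\tag{1}$$
It follows that $\Omega(V_1,V_2,\cdot)=\pi^*\theta$ for a nowhere vanishing holomorphic 1-form $\theta$ near $A$. Our second assumption is:

**(H2)** After multiplying $\Omega$ by a non-zero constant, $\operatorname{Im}\theta$ restricts to zero on $\partial A$.

We then call $X$ *admissible*, and we fix this $\Omega$. A Kähler form on $X$ is *adapted* if it is $G_0$-invariant over a neighbourhood of $A$ and $G_i$-invariant over a neighbourhood of $D_i$ for $i=1,2$.

### 1.3 Results

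**Theorem A.** *Let $X$ be admissible. For every adapted Kähler form there is an SL fibration $f:X\to S^3$. Its discriminant is the disjoint union of finitely many circles and, if $m_1m_2>0$, a trivalent graph with $\chi(X)=2m_1m_2$ vertices.*

**Theorem B.** *Let $X$ be admissible and let $\omega_0$ be any Kähler form on $X$. Let $\omega_\lambda$ be the Ricci-flat Kähler form in the class $[\omega_0+\lambda\pi^*\omega_{FS}]$. There are constants $c,C_k>0$ and, for all large $\lambda$, smooth functions $\psi_\lambda$ with*
$$\|\psi_\lambda\|_{C^k(X)}\le C_k\,e^{-c\sqrt\lambda}\qquad(k=0,1,2,\dots)$$
*such that $\omega_\lambda+i\partial\bar\partial\psi_\lambda$ is an adapted Kähler form. In particular it has an SL fibration over $S^3$. The norms may be taken with respect to either $\omega_0$ or $\omega_\lambda$.*

**Corollary C.** *For large $\lambda$, the Ricci-flat manifold $(X,\omega_\lambda)$ has a Lagrangian torus fibration over $S^3$, with singular fibres as in Theorem A, whose Lagrangian angle is $O(e^{-c\sqrt\lambda})$ uniformly on the smooth parts of all fibres.*

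**Theorem D.** *For every $n\ge3$ there is a compact simply connected Kähler $n$-fold with trivial canonical bundle and $h^{p,0}=0$ for $0<p<n$ that has an SL fibration over $S^n$ for some Kähler metric.*

Section 2 shows that Goldstein's threefold is admissible and that his metric is adapted, so Theorem A contains his fibration theorem. It also shows that every pair $2\le m_1,m_2\le9$ occurs.

To my knowledge, these are the first SL fibrations of compact Calabi–Yau threefolds with $\chi\ne0$ for any smooth Kähler metric. Theorem B appears to be new even for Goldstein's threefold, and Theorem D for $n\ge5$.

We do not prove that the Ricci-flat metric itself has an SL fibration, and we do not study mirror fibrations. Joyce [Jo] argues that for generic metrics the discriminant has codimension one. So one should not expect Theorem B to hold with $\psi_\lambda=0$ and the same singular fibres.

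There are two main new ingredients. Proposition 1 fills a complex surface with SL tori for an *arbitrary* Kähler form. Proposition 2 bounds the collapsing Ricci-flat metrics polynomially *across the singular fibres* of $\pi$.

## 2. Examples

**Goldstein's threefold.** Let $E=\mathbb C/(\mathbb Z+i\mathbb Z)$. The threefold is the resolution of $E^3/\langle\alpha,\beta\rangle$, where
$$\alpha(z)=(\tfrac12-z_1,\tfrac12-z_2,z_3),\qquad\beta(z)=(-z_1,z_2,-z_3).$$
The resolved quotients of the $(z_1,z_2)$-torus and the $(z_1,z_3)$-torus are rational elliptic surfaces over the quotient of the $z_1$-torus. The threefold is their fibre product.

Each surface has two $I_0^*$ fibres, lying over $\operatorname{Re}z_1=\frac14$ and $\operatorname{Re}z_1=0$ respectively. Take $A=\{\frac1{16}\le\operatorname{Re}z_1\le\frac3{16}\}$, and take $a_1,a_2$ in the imaginary directions. Then $\theta$ is a constant multiple of $dz_1$, so (H2) holds. Goldstein's metric, with small gluing regions, is flat over $A$ and a product with a flat torus over each $D_i$. So it is adapted.

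**General construction.** Let $p_i:S_i\to\mathbb P^1$ be any two rational elliptic surfaces with section whose fibres at $\infty$ have types $I_{m_i}$. All values $0\le m_i\le9$ occur [Pe]. We claim that for large $|s|$ the fibre product $\{p_1+p_2=s\}$ satisfies (H1) and (H2).

Let $dp_i\wedge\alpha_i$ be a 2-form on $S_i$ with no zeros and with a simple pole along the fibre at $\infty$. After scaling, the period of $\alpha_i$ over $a_i$ is $\varpi_i(p)=p^{-1}+O(p^{-2})$ as $p\to\infty$. With $w=p_1$ we have
$$\Omega=dw\wedge\alpha_1\wedge\alpha_2,\qquad\theta=\varpi_1(w)\,\varpi_2(s-w)\,dw.$$

Put $z=w/(w-s)$ and let $o$ be the point $z=1$. As $s\to\infty$, the finite critical values of $p_1$ tend to $z=0$ and those of $p_2$ tend to $z=\infty$. Moreover
$$s\theta=(1+O(|s|^{-1}))\,dz/z\qquad\text{on }\tfrac14\le|z|\le4.$$
Rescale $\Omega$ so that $\oint_{|z|=1}\theta=1$. Then $\zeta=\exp(2\pi i\int_1^z\theta)$ converges uniformly to $z$. For large $|s|$, the annulus $A=\{\frac12\le|\zeta|\le2\}$ satisfies both hypotheses.

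For $2\le m_1,m_2\le9$, the number $\chi=2m_1m_2$ takes 31 values. For example, $m_1=m_2=9$ gives a Calabi–Yau compactification, with $\chi=162$, of
$$x_1+x_2+\frac1{x_1x_2}+y_1+y_2+\frac1{y_1y_2}=s.$$
This is the mirror family of the bicubic in $\mathbb P^2\times\mathbb P^2$.

## 3. Filling a surface with special Lagrangian tori

The use of pseudoholomorphic curves here is Goldstein's idea. His control of the singular curves relies on the periods and finite symmetries of one Kummer surface. We replace it with topological arguments.

**Proposition 1.** *Let $Y$ be a compact connected domain with smooth boundary in a complex surface that has a Kähler form $\omega$ and a nowhere vanishing holomorphic 2-form $\eta$. Assume:*

1. *$H_1(Y;\mathbb Q)=0$;*
2. *a neighbourhood of $\partial Y$ is a smooth bundle of SL tori over $S^1\times(-1,1)$, and $\partial Y$ is the preimage of $S^1\times\{0\}$.*

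*Then the bundle extends to an SL fibration $f:Y\to B$ over a closed disc. There are finitely many singular fibres. Each is either a sphere with one singular point or a finite union of embedded spheres.*

**Proof.** Choose a function $\rho>0$ with $\rho^2\omega^2=(\operatorname{Re}\eta)^2$. At each point, $(\rho\omega,\operatorname{Re}\eta,\operatorname{Im}\eta)$ is a hyperkähler triple. Let $J$ be the almost complex structure corresponding to the symplectic form $\operatorname{Re}\eta$.

The form $\operatorname{Im}\eta+i\rho\omega$ is a nowhere vanishing $(2,0)$-form for $J$. So $c_1(J)=0$, and a surface is SL exactly when it is a $J$-curve.

We use the following facts from [MW]:

- distinct irreducible $J$-curves intersect positively;
- in suitable $C^1$ coordinates, a $J$-curve germ is a holomorphic curve germ;
- an irreducible compact curve of geometric genus $g$ satisfies the adjunction formula
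$$C^2=2g-2+2\delta,\tag{2}$$
where each singular point contributes a positive integer to $\delta$.

Let $F\in H_2(Y;\mathbb Z)$ be the class of the boundary tori. It is represented by a torus just outside $Y$, so $C\cdot F=0$ for every compact curve $C\subset Y$. Positivity of intersections gives:

$(*)$ *An irreducible compact $J$-curve in $Y$ that meets an effective $J$-cycle of class $F$ is a component of it.*

**Step 1: regular leaves.** Let $L$ be an embedded $J$-torus. By McLean's theorem, in the form [Go1, Lemma 3.1.1], its SL deformations form a smooth 2-dimensional family. The tangent vectors are the normal fields $\xi$ for which $\alpha=\iota_\xi\omega|_L$ satisfies $d\alpha=d(\rho*\alpha)=0$.

Locally $\alpha=du$ with $\operatorname{div}(\rho\nabla u)=0$. So if $\alpha\not\equiv0$, its zeros are isolated and have negative index [HW]. Since $\chi(L)=0$, there are none. The deformations of $L$ therefore fibre a neighbourhood of $L$ as a trivial bundle.

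Call an embedded $J$-torus in $Y$ of class $F$ a *regular leaf*. By $(*)$, distinct regular leaves are disjoint. Their union $U$ is open in $Y$ and contains a collar of $\partial Y$. It is a smooth torus bundle over an oriented surface $B_0$ with one boundary circle.

**Step 2: limits.** Call any Hausdorff limit of regular leaves a *leaf*. The leaves cover $\overline U$. By Gromov compactness [Gm], each leaf is the support of a connected effective cycle $\sum n_kC_k$ of class $F$. By $(*)$ and connectedness, two leaves are equal or disjoint.

Suppose a leaf has several components. Then $C_k\cdot F=0$ forces $C_k^2<0$. By (2), each component is an embedded sphere of square $-2$. Choosing one component from each reducible leaf gives pairwise orthogonal classes of square $-2$. So there are at most $b_2(Y)$ reducible leaves.

An irreducible leaf $C$ has $C^2=0$. By (2), it is an embedded torus or a sphere with $\delta=1$. If it is a torus, its deformations fill a neighbourhood. Nearby regular leaves meet these deformations and so, by $(*)$, are among them. Hence $[C]=F$ and $C$ is regular.

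The remaining leaves are spheres with $\delta=1$, which we call *rational leaves*. A rational leaf has either one transverse double point or one singular branch. Its Euler characteristic is $1$ or $2$.

**Step 3: there are countably many rational leaves.** Let $u:S^2\to Y$ be the normalisation of a rational leaf $C$. We claim that every continuous map $u'$ sufficiently $C^0$-close to $u$ meets $C$.

At a double point this holds because the two branches have non-zero local intersection number.

At a singular branch, a small ball $\mathbb B$ meets $C$ in the cone over a non-trivial knot $K\subset S^3$. Let $D\subset S^2$ be the disc that $u$ maps onto the cone of half the radius. If $u'$ misses $C$, then $u'(\partial D)$ is null-homotopic in $\mathbb B\setminus C\simeq S^3\setminus K$. But its radial projection lies in a punctured tubular neighbourhood of $K$ and runs once along $K$. This is impossible, because the peripheral subgroup of a non-trivial knot injects into the knot group. The claim follows.

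Distinct leaves are disjoint. So choosing one normalisation for each rational leaf gives a discrete subset of the separable metric space $C^0(S^2,Y)$. Such a set is countable.

**Step 4: the leaf space is a disc.** The closed set $Z=\overline U\setminus U$ is a countable union of smooth images of $S^2$. It has zero 3-dimensional Hausdorff measure, so it disconnects no connected open subset of $Y$. Since $U$ is open and closed in $Y\setminus Z$, we get $U=Y\setminus Z$. Thus the leaves partition $Y$.

The set of leaves is compact in the Hausdorff metric, so the corresponding equivalence relation is closed. The leaf space $B$ is therefore compact, metrisable and locally connected. Let $f:Y\to B$ be the quotient map. The set $\Delta=B\setminus B_0$ is compact and countable.

If $W\subset B$ is non-empty, open and connected, then so is $f^{-1}(W)$. Hence so is $W\setminus\Delta=f(f^{-1}(W)\setminus Z)$. These properties characterise $B$ as the end compactification of $B_0$ [AS, Ch. I, §6].

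Every simple closed curve in the interior of $B_0$ separates. Otherwise its preimage would be a closed oriented hypersurface crossed exactly once by some loop, contradicting $H_1(Y;\mathbb Q)=0$. So $B_0$ is planar. By the classification of surfaces [Ri], $B_0$ is a closed disc minus a compact totally disconnected subset of the interior. Its end compactification $B$ is a closed disc.

**Step 5: $\Delta$ is finite.** Suppose not. Isolated points are dense in a countable compact metric space, so infinitely many isolated points $b\in\Delta$ correspond to rational leaves.

Let $N_b$ be the preimage of a small closed disc about such a point. Since $f$ is a bundle over the punctured disc, $N_b$ deformation retracts onto the preimage of each smaller concentric disc. Continuity of Čech cohomology gives $\chi(N_b)=\chi(f^{-1}(b))\ge1$.

Join $k$ such discs by bands in $B_0$ to form one disc, and let $N$ be its preimage. Then $\chi(N)\ge k$, so $b_2(N)\ge k-1$. On the other hand, $\partial N$ is a torus bundle over a circle, so $b_2(\partial N)\le3$. The Mayer–Vietoris sequence gives $b_2(N)\le b_2(Y)+3$. This is a contradiction for large $k$. ∎

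## 4. Proof of Theorem A

Let $\omega$ be adapted, and let $I$ denote the complex structure of $X$. Put $Y_i=S_i|_{D_i}$ and $k_i=\int_{E_i}\omega$. The projection $q_i:X_{D_i}\to Y_i$ is a principal $G_i$-bundle, trivialised by the zero section of $S_j$.

**Step 1: topology.** Let $Z_i$ be the fibre of $S_i$ over $o$. Then $S_i\setminus Z_i$ deformation retracts onto $Y_i$. By duality and $H^3(S_i)=0$,
$$H_1(Y_i;\mathbb Q)\cong H^3(S_i,Z_i;\mathbb Q)\cong\operatorname{coker}\big(H^2(S_i;\mathbb Q)\to H^2(Z_i;\mathbb Q)\big).$$
The components of a fibre are linearly independent in homology, so $H_1(Y_i;\mathbb Q)=0$.

Let $c_1\subset E_1$ and $c_2\subset E_2$ be loops. Transport the torus $c_1\times c_2$ into $X_{D_1}\cong Y_1\times G_1$, where it is rationally null-homologous. This gives
$$\int_{c_1\times c_2}\omega=0.\tag{3}$$

**Step 2: moment maps.** The form $\iota_{V_j}\omega$ is closed over a slightly larger disc containing $D_i\cup A$. Because $\pi$ has a section, the first homology of this region is generated by a smooth fibre.

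The period of $\iota_{V_j}\omega$ on a loop $c\subset E_j$ is $\pm(a_j\cdot c)k_j$. On loops in $E_i$ it is zero, by (3). So there is a function $\mu_j$ with values in $\mathbb R/k_j\mathbb Z$ and $d\mu_j=\iota_{V_j}\omega$.

If $V,W$ are commuting symplectic vector fields, then $\omega(V,W)$ is locally constant. In our case the periods determine these constants, and we obtain:

- $\mu_1$ and $\mu_2$ are $G_0$-invariant;
- $\mu_i$ is $G_i$-invariant over a neighbourhood of $\partial D_i$;
- $G_i$ shifts $\mu_j$ by a surjective homomorphism $G_i\to\mathbb R/k_j\mathbb Z$ whose kernel is the circle generated by $V_j$.

Write $T=\mathbb R/k_1\mathbb Z\times\mathbb R/k_2\mathbb Z$ and $\mu=(\mu_1,\mu_2)$.

**Step 3: the middle.** By (H2), $\operatorname{Im}\theta=dh$ near $A$. The function $h$ has no critical points and is constant on each boundary circle. So $h:A\to h(A)$ is a circle bundle over an interval. Following [Go2, Gr], set
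$$f_0=(\mu,h\circ\pi):X_A\to T\times h(A).$$

We have $d\mu_k(IV_l)=g(V_k,V_l)$. So $f_0$ is a submersion wherever $G_0$ acts freely. At such a point the fibre has a tangent basis $V_1,V_2,W$, with
$$\omega(V_1,V_2)=0,\qquad\omega(V_k,W)=d\mu_k(W)=0,\qquad\operatorname{Im}\Omega(V_1,V_2,W)=dh(\pi_*W)=0.$$
So the fibre is SL there.

To identify the fibres, we show that
$$\Psi=(\pi,\mu):X_A/G_0\to A\times T$$
is a homeomorphism.

For a smooth fibre $X_z$, the map $X_z/G_0\to T$ is a covering of tori. By the period computation it is an isomorphism on $H_1$. So $\Psi$ is a diffeomorphism over the regular values of $\pi$. It is surjective by compactness.

Now let $y\in\{o\}\times T$. For each small ball $W$ about $y$, the set $\Psi^{-1}(W\setminus(\{o\}\times T))$ is connected and dense in $\Psi^{-1}(W)$. Since $\Psi$ is proper, $\Psi^{-1}(y)$ is connected.

It is also countable. Indeed, $X_o$ is a finite union of orbits $O$ of the complexified torus, and $\mu$ is an immersion on each $O/G_0$ because $\omega(V,IV)=|V|^2$. A countable connected metric space is a point, so $\Psi$ is a homeomorphism.

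Thus a fibre of $f_0$ consists of exactly one $G_0$-orbit over each point of a circle $\{h=\text{const}\}$. Let $\Gamma\subset T\times\{h(o)\}$ be the image of the non-free orbits. Off $\Gamma$, the map $f_0$ is a smooth $T^3$-bundle. In a fibre over $\Gamma$, exactly one orbit has shrunk to a circle or a point.

By (1), the non-free orbits make up the singular locus of $X_o$. If $m_1m_2=0$, this consists of $m_1+m_2$ elliptic curves, and $\Gamma$ consists of as many circles. Otherwise it consists of rational curves meeting in threes at $2m_1m_2$ fixed points. Then $\Gamma$ is a trivalent graph with $2m_1m_2$ vertices.

**Step 4: the ends.** Work over a neighbourhood of $D_i$. By Step 2, each level set $\mu_j^{-1}(t)$ is a principal circle bundle over $S_i$. The restriction of $\omega$ to it is $q_i^*\omega_{Y_i}$ for a closed form $\omega_{Y_i}$.

This form is Kähler. Indeed, the orthogonal complement of $\operatorname{span}(V_j,IV_j)$ is tangent to the level set, and $dq_i$ maps it complex linearly and isomorphically onto $TS_i$. The form does not depend on $t$, because $G_i$ permutes the level sets transitively.

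Similarly, $\iota_{V_j}\Omega=q_i^*\eta_i$ for a nowhere vanishing holomorphic 2-form $\eta_i$. A surface $C$ is SL for $(\omega_{Y_i},\eta_i)$ exactly when $q_i^{-1}(C)\cap\mu_j^{-1}(t)$ is SL in $X$.

The map $(\mu_i,h)$ descends to a neighbourhood of $\partial Y_i$. Step 3 applies on a neighbourhood of $A$, so this map is a bundle of SL tori. Proposition 1 extends it to an SL fibration $f_{Y_i}:Y_i\to B_i$, where $B_i$ is a disc with boundary $\mathbb R/k_i\mathbb Z$. Then
$$f_i=(f_{Y_i}\circ q_i,\ \mu_j):X_{D_i}\to B_i\times\mathbb R/k_j\mathbb Z$$
is an SL fibration. Its discriminant consists of finitely many circles, and near the boundary its fibres are those of $f_0$.

The three maps glue. The base is
$$(B_1\times\mathbb R/k_2\mathbb Z)\ \cup\ (T\times h(A))\ \cup\ (\mathbb R/k_1\mathbb Z\times B_2),$$
which is the standard genus one splitting of $S^3$. ∎

## 5. Polynomial bounds across the singular fibres

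In Sections 5 and 6 we write $\omega=\omega_\lambda$. All constants are independent of $\lambda$, which is large.

The form $\omega^3$ is a constant multiple of $i\Omega\wedge\bar\Omega$, and its integral is $O(\lambda)$. Hence
$$\omega^3\le C\lambda\,\omega_0^3.\tag{4}$$
We quote two published estimates.

**(T)** Over any compact set of regular values of $\pi$,
$$C^{-1}(\omega_0+\lambda\pi^*\omega_{FS})\le\omega\le C(\omega_0+\lambda\pi^*\omega_{FS}).$$
See Tosatti [To], [GTZ, Lemma 4.1] and [HT].

**(SW)** Suppose a Ricci-flat Kähler form satisfies $Q^{-1}\omega_0\le\omega\le Q\omega_0$ on a fixed ball, with $Q>1$. Then on the ball of half the radius its $C^k(\omega_0)$ norm is at most $C_kQ^{\alpha_k}$. This is [SW, Corollary 1.2], applied to a stationary Kähler–Ricci flow.

**Proposition 2.** *There are constants $N,N_k,C_k$ such that, on all of $X$,*
$$\lambda^{-N}\omega_0\le\omega\le\lambda^N\omega_0,\qquad\|\omega\|_{C^k(\omega_0)}\le C_k\lambda^{N_k}.$$

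**Proof.** By (4), (T) and (SW), it suffices to prove $\operatorname{tr}_\omega\omega_0\le\lambda^N$ near each singular fibre.

Let $z$ be a coordinate centred at a critical value, such that $\{|z|\le2\}$ contains no other critical value. Over this disc write $\omega=\omega_0+i\partial\bar\partial\Phi$. Put $\mathcal T=\pi^{-1}\{|z|\le1\}$ and $\ell(z)=1+\log(1/|z|)$.

**Step 1: fibrewise oscillation.** We show that
$$\operatorname{osc}_{X_z}\Phi\le C\ell(z)\qquad(0<|z|\le1).\tag{5}$$

Over the disc, $S_i$ has a holomorphic symplectic form. Let $W_i$ be the Hamiltonian vector field of $z$. It is tangent to the fibres and non-zero where $z\ne0$. It induces a holomorphic vector field on the fibre product, which lifts to $X$ by Hartogs' theorem.

Since $\omega$ is Ricci-flat, the Bochner formula shows that $|W_i|_\omega^2$ is subharmonic. By (T) it is bounded on $\partial\mathcal T$. So $|W_i|_\omega\le C$ on $\mathcal T$. By the Nullstellensatz, also $|W_i|_{\omega_0}\ge c|z|^{d}$ for some $d>0$.

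Identify a curve $E_i\times\{\mathrm{pt}\}\subset X_z$ with $\mathbb C/(\mathbb Z+\tau\mathbb Z)$, where $\tau$ is in the standard fundamental domain. Let $w$ be the coordinate. The $j$-invariant is meromorphic in $z$, so $\frac{\sqrt3}2\le\operatorname{Im}\tau\le C\ell(z)$.

On this curve, $\partial_w=\varpi W_i$ for a constant $\varpi$. The $\omega_0$-area of the curve is fixed, so $|\varpi|\le C|z|^{-d}$. Thus $\omega$ and $\omega_0$ have densities at most $C|z|^{-2d}$ with respect to Lebesgue measure in $w$. They have the same fixed total mass.

By the product formula for the theta function, a Green function of the curve is
$$\mathcal G(w)=-\frac1{2\pi}\log|\sin\pi w|+\frac{(\operatorname{Im}w)^2}{2\operatorname{Im}\tau}+O(1),\qquad|\operatorname{Im}w|\le\tfrac12\operatorname{Im}\tau.$$
So $|\mathcal G|\le C(\ell(z)+\log^+(1/\delta))$, where $\delta$ is the distance to the origin in the curve.

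Up to an additive constant, $\Phi$ is a fixed multiple of $\mathcal G*(\omega-\omega_0)$. Where $\delta\ge|z|^d$ we use the mass bound, and where $\delta<|z|^d$ we use the density bound. Each part contributes at most $C\ell(z)$. Moving along the two factors of $X_z$ in turn gives (5).

**Step 2: a potential of size $\log\lambda$.** We construct a smooth function $v$ on $\mathcal T$ with
$$i\partial\bar\partial v\le\omega-\omega_0,\qquad|v|\le C\log\lambda.\tag{6}$$

There is $a>0$ with $\operatorname{vol}_{\omega_0}\{|z|<r\}\le Cr^a$ for all small $r$. Fix $r=\lambda^{-3/a}$.

Let $\sigma$ be the zero section of $\pi$. Since $\sigma^*\omega>0$, the function $\Phi\circ\sigma+C|z|^2$ is subharmonic for a fixed $C$. On $\{|z|<r\}$ replace it by the harmonic function with the same boundary values. The result $b$ is continuous and subharmonic.

By mollification, choose a smooth subharmonic $\hat b$ with $|\hat b-b|\le1$ on the closed unit disc. Put $v=\Phi-\hat b\circ\pi$. The first inequality in (6) holds. By (5), the second holds where $|z|\ge r$. It remains to treat the region $|z|<r$.

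*Upper bound.* Each point of the central fibre has a polydisc chart $P'\times P''\subset\mathbb C^2\times\mathbb C$ with $z\ne0$ on $\overline{P'}\times\partial P''$. Fix finitely many such charts covering the central fibre, each with a bounded potential for $\omega_0$.

For small $r$ these charts cover $\{|z|<r\}$, and this region is relatively compact in each slice $\{x\}\times P''$. On it, the sum of $\Phi-b\circ\pi$ and the local potential is plurisubharmonic. The maximum principle on slices gives $v\le C\log\lambda$.

*Lower bound.* We use the Alexandrov–Bakelman–Pucci argument of Błocki [Bl]. We may assume that the minimum of $v$ is attained where $|z|<r$. Take a coordinate ball $\{|x|\le1\}\subset\mathcal T$ of fixed size centred at that point. Fix $\varepsilon>0$ with $\varepsilon\,i\partial\bar\partial|x|^2\le\omega_0$, and put $\tilde v=v+\varepsilon|x|^2$.

Let $Q$ be the set of points where $|D\tilde v|<\varepsilon/2$ and where the tangent plane lies below the graph of $\tilde v$ over the whole ball. For $|p|<\varepsilon/2$, the function $\tilde v-p\cdot x$ has an interior minimum. So $D\tilde v(Q)$ contains the ball of radius $\varepsilon/2$.

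On $Q$ we have $v\le\min v+\varepsilon/2$, $D^2\tilde v\ge0$ and $0\le i\partial\bar\partial\tilde v\le\omega$. By (4), on $Q$,
$$\det D^2\tilde v\le C\det(\tilde v_{k\bar l})^2\le C\lambda^2.$$
The area formula gives $\operatorname{vol}Q\ge c\lambda^{-2}$. But $\operatorname{vol}\{|z|<r\}\le C\lambda^{-3}$. So $Q$ contains a point with $|z|\ge r$, and therefore $\min v\ge-C\log\lambda$. This proves (6).

**Step 3: the trace bound.** The Chern–Lu inequality gives
$$\Delta_\omega\log\operatorname{tr}_\omega\omega_0\ge-C_0\operatorname{tr}_\omega\omega_0,$$
where $C_0$ depends only on $\omega_0$. By (6), $\Delta_\omega v\le3-\operatorname{tr}_\omega\omega_0$. So $H=\log\operatorname{tr}_\omega\omega_0-(C_0+1)v$ satisfies
$$\Delta_\omega H\ge\operatorname{tr}_\omega\omega_0-3(C_0+1).$$

At a maximum point of $H$ on $\mathcal T$ we therefore have $\operatorname{tr}_\omega\omega_0\le C$. For an interior point this follows from the last inequality, and for a boundary point it follows from (T). Hence
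$$\operatorname{tr}_\omega\omega_0\le Ce^{(C_0+1)\operatorname{osc}v}\le\lambda^N\qquad\text{on }\mathcal T.\qquad∎$$

## 6. Exponential symmetry and the proof of Theorem B

For elliptic K3 surfaces, Gross and Wilson [GW2] obtained exponentially accurate approximations of the collapsing metrics by gluing. The following argument needs no model metric near the singular fibres.

**Proposition 3.** *Let $G$ be one of $G_0,G_1,G_2$, acting over a connected open set $U\subsetneq\mathbb P^1$. Let $P$ denote averaging over $G$. There is a unique smooth real function $\varphi$ on $X_U$ with*
$$\omega-P\omega=i\partial\bar\partial\varphi,\qquad P\varphi=0.$$
*For each compact $K\subset U$ there are $c,C_k>0$ with $\|\varphi\|_{C^k(X_K,\omega_0)}\le C_ke^{-c\sqrt\lambda}$ for all $k$.*

**Proof.** *Uniqueness.* A pluriharmonic function is constant on the fibres of $\pi$. So it vanishes if its average does.

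*Existence.* Put $\gamma=\omega-P\omega$. For $V\in\operatorname{Lie}G$, the form $(\iota_V\gamma)^{0,1}$ is $\bar\partial$-closed and has zero average. Average the identity
$$\exp(V)^*\gamma-\gamma=d\int_0^1\exp(tV)^*\iota_V\gamma\,dt$$
over $V$ in a fundamental domain of $G$. This gives $\gamma=d\xi$, with $\xi$ real, $\bar\partial\xi^{0,1}=0$ and $P\xi=0$.

Translations act trivially on the Dolbeault cohomology of a torus. So the class of $\xi^{0,1}$ vanishes on every smooth fibre.

Since $U$ is Stein, $H^1(X_U,\mathcal O)=H^0(U,R^1\pi_*\mathcal O_X)$. The sheaf $R^1\pi_*\mathcal O_X\cong R^1\pi_*K_X$ is torsion free by Kollár's theorem [Ko]. Hence $\xi^{0,1}=\bar\partial\phi$ for a smooth function $\phi$, and $\gamma=2i\partial\bar\partial\operatorname{Im}\phi$. Subtracting the average of $2\operatorname{Im}\phi$ gives $\varphi$.

*Decay over regular values.* For $g\in G$, put $u=g^*\varphi-\varphi$ and $\omega'=g^*\omega$. Since $g$ preserves $\Omega$, we have $\omega'^3=\omega^3$. Therefore
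$$i\partial\bar\partial u\wedge(\omega^2+\omega\wedge\omega'+\omega'^2)=0.\tag{7}$$
This is a linear elliptic equation for $u$ with no lower order terms. The form $\omega'$ satisfies (T) uniformly in $g$.

Since $Pu=0$, the function $u$ vanishes somewhere on each fibre. Over a compact set of regular values, its fibrewise Laplacian is bounded by (T). So $m(z)=\sup_{X_z}|u|$ is bounded there, uniformly in $\lambda$ and $g$.

Near a point $z_0$ of such a compact set, $X$ is the quotient of a disc times $\mathbb C^2$ by the lattices $\bigoplus_i(\mathbb Z+\tau_i(z)\mathbb Z)$. On the cover use coordinates $(\zeta,w_1,w_2)$, where $\zeta=\sqrt\lambda(z-z_0)$. Consider Euclidean balls $\mathbb B_R$ about the origin, with $R\le c\sqrt\lambda$.

The deck transformations that move points of $\mathbb B_R$ into a fundamental domain replace $dw_i$ by
$$dw_i+n\,\tau_i'(z)\,\lambda^{-1/2}d\zeta,\qquad|n|\le C(R+1).$$
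So by (T), $\omega$ and $\omega'$ are uniformly equivalent to the Euclidean metric on $\mathbb B_R$, with constants independent of $R$ and $\lambda$.

Fix $R_0$ so that the image of $\mathbb B_{R_0}$ contains $X_{z_0}$. The Krylov–Safonov estimate [GT, Corollary 9.24], applied to (7), gives some $\alpha>0$ with
$$m(z_0)\le\operatorname{osc}_{\mathbb B_{R_0}}u\le C(R_0/R)^\alpha\sup_{\mathbb B_R}|u|.$$
For a fixed large $R$, this implies
$$m(z_0)\le\tfrac12\sup\{m(z):|z-z_0|\le R/\sqrt\lambda\}.$$
We can iterate this inequality $\lfloor c\sqrt\lambda\rfloor$ times without leaving a slightly larger compact set of regular values. Hence $m\le Ce^{-c\sqrt\lambda}$ on each compact set of regular values in $U$.

*Decay everywhere.* Choose a compact domain $K'\subset U$ that contains $K$ in its interior and has no critical value on its boundary. The maximum principle for (7) gives $|u|\le Ce^{-c\sqrt\lambda}$ on $X_{K'}$. Averaging over $g$ gives the same bound for $\varphi$.

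By Proposition 2, each $C^l$ norm of $i\partial\bar\partial\varphi$ on $X_{K'}$ is polynomially bounded in $\lambda$. By interior Schauder estimates for $\omega_0$, so is each $C^l$ norm of $\varphi$ over a slightly smaller domain. The interpolation inequality
$$\|\varphi\|_{C^k}\le C_k\|\varphi\|_{C^0}^{1/2}\|\varphi\|_{C^{2k}}^{1/2}$$
finishes the proof, with $c$ replaced by $c/3$. ∎

**Proof of Theorem B.** Choose connected open neighbourhoods $U_0,U_1,U_2$ of $A,D_1,D_2$ over which the respective groups act, with $U_1\cap U_2=\emptyset$. Let $P_l$ and $\varphi_l$ be given by Proposition 3. Fix cutoff functions $\chi_l$ on the base, compactly supported in $U_l$ and equal to $1$ near $A,D_1,D_2$ respectively.

First put
$$\phi=\chi_1\varphi_1+\chi_2\varphi_2,\qquad\tilde\omega=\omega-i\partial\bar\partial\phi.$$
Over a neighbourhood of $D_i$ we have $\tilde\omega=P_i\omega$. Over $U_0$ we have
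$$\tilde\omega-P_0\tilde\omega=i\partial\bar\partial\tilde\varphi,\qquad\tilde\varphi=\varphi_0-\phi+P_0\phi,\qquad P_0\tilde\varphi=0.$$

Now put
$$\psi_\lambda=-\phi-\chi_0\tilde\varphi,\qquad\omega^\sharp=\omega+i\partial\bar\partial\psi_\lambda.$$
Over a neighbourhood of $A$, $\omega^\sharp=P_0\tilde\omega$, which is $G_0$-invariant.

Over the part of $U_0$ near $D_i$, the group $G_i$ commutes with $G_0$ and preserves $\tilde\omega$. By the uniqueness argument in Proposition 3, it preserves $\tilde\varphi$. So $\omega^\sharp$ is $G_i$-invariant over a neighbourhood of $D_i$.

Proposition 3 gives $\|\psi_\lambda\|_{C^k(\omega_0)}\le C_ke^{-c\sqrt\lambda}$. By Proposition 2, the same bound holds in the norms of $\omega_\lambda$ after decreasing $c$. In particular $\omega^\sharp>0$ for large $\lambda$. So $\omega^\sharp$ is an adapted Kähler form, and Theorem A applies. ∎

**Proof of Corollary C.** Apply Moser's argument to the forms $\omega+t\,i\partial\bar\partial\psi_\lambda$, $0\le t\le1$. By Theorem B and Proposition 2, the Moser vector field is exponentially small in every $C^k$ norm. So there is a diffeomorphism $\Theta$, exponentially close to the identity, with $\Theta^*\omega=\omega^\sharp$.

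The fibres of $f\circ\Theta^{-1}$ are Lagrangian for $\omega$. By Proposition 2,
$$|\Theta^*\Omega-\Omega|_{\omega^\sharp}\le Ce^{-c\sqrt\lambda}\,|\Omega|_{\omega^\sharp}.$$
On an orthonormal basis of an SL plane for $\omega^\sharp$, the value of $\Omega$ is real, and its modulus is a fixed multiple of $|\Omega|_{\omega^\sharp}$. The bound on the angle follows. ∎

## 7. Proof of Theorem D

This construction extends Goldstein's remark on a fourfold. For $1\le j<n$, let $g_j$ act on $E^n$ by
$$(z_j,z_{j+1})\mapsto(\tfrac12-z_j,\,-z_{j+1}),$$
fixing the other coordinates. These involutions generate a group $G\cong(\mathbb Z/2)^{n-1}$. It preserves $\Omega=i^{-n}dz_1\wedge\dots\wedge dz_n$ and the flat SL fibration $x=\operatorname{Re}z:E^n\to T^n$.

**Local structure.** In the $(x_j,x_{j+1})$-torus, take the closed discs of radius $1/10$ about the four fixed points of $g_j$. Let $N_j\subset T^n$ be the preimage of their union. Each $N_j$ is $G$-invariant, and $N_j\cap N_{j+1}=\emptyset$.

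Given $x\in T^n$, put $\Lambda=\{j:x\in N_j\}$. This set has no two consecutive elements. Let $W$ be the product of the corresponding discs, slightly enlarged, with short intervals about $x$ in the remaining coordinates. Then $W$ misses $N_k$ for $k\notin\Lambda$. It is invariant under $G_\Lambda=\langle g_j:j\in\Lambda\rangle$.

Every $g\notin G_\Lambda$ moves $W$ off itself. There are two cases.

- If $g$ involves two consecutive generators, it shifts some coordinate by $\frac12$.
- Otherwise $g$ acts as $g_k$ on $(x_k,x_{k+1})$ for some $k\notin\Lambda$. The projection of $W$ to these coordinates is a small rectangle. If it met its image, it would contain a fixed point of $g_k$, which is impossible.

So over $W/G_\Lambda$, the orbifold $E^n/G$ is a product of flat annuli and copies of $(\text{disc}\times T^2)/\pm1$. Replacing each such copy by its minimal resolution $Y$ gives a crepant resolution $M_n$.

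**The fibration.** The surface $Y$ is simply connected. It carries a Kähler form that equals the flat form near its boundary. By Proposition 1, the flat SL tori near the boundary extend to an SL fibration of $Y$ over a disc. Identify this disc with $\text{disc}/\pm1$, compatibly with the flat fibration near the boundary.

Make these choices once for each $G$-orbit of discs, and transport them by $G$. This is consistent, because the stabiliser of a disc acts on $(z_j,z_{j+1})$ through $\langle g_j\rangle$. It preserves the SL condition, because $G$ changes $dz_j\wedge dz_{j+1}$ only by signs.

The product Kähler forms and product fibrations agree on overlaps. Products of SL submanifolds are SL. So we obtain an SL fibration $M_n\to T^n/G$.

**The base.** We show by induction that $T^n/G\cong S^n$, with $x_n\mapsto\frac12-x_n$ acting as a reflection. This is clear for $n=1$. By the inductive hypothesis, $T^n/G$ is the quotient of $S^{n-1}\times S^1$ by a simultaneous reflection of both factors. This quotient is the double of the ball $D^{n-1}\times[0,\frac12]$, and $x_n\mapsto\frac12-x_n$ acts on it as a reflection.

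**The manifold.** The group of all lifts of $G$ to $\mathbb C^n$ is generated by elements with fixed points, namely the lifts of $g_j$ that change only $z_j$ and $z_{j+1}$. So $E^n/G$ is simply connected. So is $M_n$, since the fibres of the resolution are products of projective lines.

Finally, a form $dz_{j_1}\wedge\dots\wedge dz_{j_p}$ is $G$-invariant only if, for every $j$, it contains both or neither of $dz_j$ and $dz_{j+1}$. Hence $h^{p,0}(M_n)=0$ for $0<p<n$. ∎

## References

- [AP] H. Argüz, T. Prince, *A note on Schoen's Calabi–Yau threefolds*, Rend. Sem. Mat. Univ. Pol. Torino 79 (2021).
- [AS] L. Ahlfors, L. Sario, *Riemann Surfaces*, Princeton, 1960.
- [Bl] Z. Błocki, *On the uniform estimate in the Calabi–Yau theorem, II*, Sci. China Math. 54 (2011).
- [CJL] T. Collins, A. Jacob, Y.-S. Lin, *Special Lagrangian submanifolds of log Calabi–Yau manifolds*, arXiv:1904.08363.
- [CM] R. Castaño-Bernard, D. Matessi, *Lagrangian 3-torus fibrations*, J. Differential Geom. 81 (2009).
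- [El] M. Elmi, *On the SYZ mirror of a compact Calabi–Yau threefold*, arXiv:2612.13084.
- [Gm] M. Gromov, *Pseudo holomorphic curves in symplectic manifolds*, Invent. Math. 82 (1985).
- [Go1] E. Goldstein, *Calibrated fibrations*, arXiv:math/9911093.
- [Go2] E. Goldstein, *Special Lagrangian submanifolds and algebraic complexity one torus actions*, arXiv:math/0003220.
- [Gr] M. Gross, *Examples of special Lagrangian fibrations*, arXiv:math/0012002.
- [GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.
- [GTZ] M. Gross, V. Tosatti, Y. Zhang, *Collapsing of abelian fibered Calabi–Yau manifolds*, Duke Math. J. 162 (2013).
- [GW1] M. Gross, P. M. H. Wilson, *Mirror symmetry via 3-tori for a class of Calabi–Yau threefolds*, Math. Ann. 309 (1997).
- [GW2] M. Gross, P. M. H. Wilson, *Large complex structure limits of K3 surfaces*, J. Differential Geom. 55 (2000).
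- [HT] H.-J. Hein, V. Tosatti, *Remarks on the collapsing of torus fibered Calabi–Yau manifolds*, Bull. London Math. Soc. 47 (2015).
- [HW] P. Hartman, A. Wintner, *On the local behavior of solutions of non-parabolic partial differential equations*, Amer. J. Math. 75 (1953).
- [Jo] D. Joyce, *Singularities of special Lagrangian fibrations and the SYZ conjecture*, Comm. Anal. Geom. 11 (2003).
- [Ko] J. Kollár, *Higher direct images of dualizing sheaves I*, Ann. of Math. 123 (1986).
- [Li] Y. Li, *Strominger–Yau–Zaslow conjecture for Calabi–Yau hypersurfaces in the Fermat family*, Acta Math. 229 (2022).
- [Lu] P. Lu, *Special Lagrangian tori on a Borcea–Voisin threefold*, arXiv:math/9902063.
- [MW] M. Micallef, B. White, *The structure of branch points in minimal surfaces and in pseudoholomorphic curves*, Ann. of Math. 141 (1995).
- [Pe] U. Persson, *Configurations of Kodaira fibers on rational elliptic surfaces*, Math. Z. 205 (1990).
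- [Ri] I. Richards, *On the classification of noncompact surfaces*, Trans. Amer. Math. Soc. 106 (1963).
- [Sc] C. Schoen, *On fiber products of rational elliptic surfaces with section*, Math. Z. 197 (1988).
- [SW] M. Sherman, B. Weinkove, *Interior derivative estimates for the Kähler–Ricci flow*, Pacific J. Math. 257 (2012).
- [To] V. Tosatti, *Adiabatic limits of Ricci-flat Kähler metrics*, J. Differential Geom. 84 (2010).
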